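# Rational curves on Calabi–Yau threefolds with a Tyurin degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Calabi–Yau threefold is expected to contain a rational curve, but the known general criteria say nothing when the Picard number is one. We prove this conjecture for threefolds that degenerate to two components meeting along a K3 surface, provided that the vanishing lattice contains a hyperbolic plane. The condition holds whenever the K3 surface has Picard number at most ten. We also prove that rational curves are Zariski dense in a very general deformation. First, we use flops to balance the normal bundles of the K3 surface. Next, we construct rational curves on its Noether–Lefschetz specializations and move them into the smooth fibers. Finally, we show that if these curves fail to reach the general fiber, then a curve of fixed degree must reach it.

**Contents.** 1. Introduction. 2. Tyurin degenerations in families. 3. Balanced models. 4. Capped curves on the double surface. 5. The neck and its periods. 6. The moduli space of stable maps into the neck. 7. Rational curves on the smooth fibers.

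## 1. Introduction

Finding rational curves on a projective manifold is a basic problem of algebraic geometry. Mori theory produces them when the canonical class is negative on some curve. When the canonical class is trivial that method gives nothing, and abelian varieties show that rational curves can be absent. For K3 surfaces the answer is known.

**Theorem 1.1** ([MM, BHT, LL, CGL]). *Every complex projective K3 surface contains infinitely many rational curves.*

In dimension three, it is an open conjecture that every Calabi–Yau threefold contains at least one rational curve. The general results are of the following kind.

**Theorem 1.2** ([Wi1, HW, Pe, Og, DF]). *A simply connected Calabi–Yau threefold contains a rational curve in each of the following cases:*

1. *its Picard number exceeds 13;*
2. *it has a non-zero effective divisor that is not ample;*
3. *its Picard number exceeds 4, and it has a non-zero nef divisor that is not ample.*

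In this paper we replace hypotheses on divisors by a hypothesis on degenerations. In a *Tyurin degeneration*, a Calabi–Yau threefold breaks into two smooth components $Y_1,Y_2$ meeting transversally along a K3 surface $D$ (Definition 2.1). Its *vanishing lattice* $T\subset H^2(D,\mathbb Z)$ consists of the classes orthogonal to the restrictions of $H^2(Y_1,\mathbb Z)$ and $H^2(Y_2,\mathbb Z)$. Write $U$ for the even unimodular lattice of signature $(1,1)$.

**Theorem 1.3** (Existence and density of rational curves, Theorem 7.1). *Let $X$ be a Calabi–Yau threefold that is deformation equivalent to a smooth fiber of a Tyurin degeneration whose vanishing lattice contains $U$. Then $X$ contains a rational curve. Moreover, rational curves are Zariski dense in a very general small deformation of $X$.*

The lattice condition is automatic if $D$ has Picard number at most 10 (Lemma 2.3). We assume no positivity on $Y_1,Y_2$, and nothing on the Picard number of $X$. The theorem does not settle the conjecture for all Calabi–Yau threefolds. In particular, we do not know how to remove the lattice condition, which enters only through Lemma 4.1.

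The proof rests on two results, which we state informally here.

**Theorem 1.4** (Balanced models, Theorem 3.4). *After flops of the total space, and possibly an exchange of $Y_1$ and $Y_2$, there are a nef and big class $\ell$ on $D$ and a curve $Z\subset D$, possibly empty, with the following properties. At a general point of $Z$, one can locally flop a rational curve from $Y_2$ into $Y_1$. The normal class $N$ of $D$ in $Y_2$ satisfies $0\le -N\cdot\ell\le\frac12 Z\cdot\ell$.*

**Theorem 1.5** (Persistence of a node, Theorem 6.2). *Let $R\cup C$ be a suitable nodal rational curve on $D$, where the class of $R$ is a multiple of $\ell$, and $C$ exists only on a Noether–Lefschetz divisor. If neither $C$ nor $R\cup C$ deforms to the general smooth fiber, then $R$ deforms to the smooth fibers over a hypersurface extending that divisor.*

We apply the second result to infinitely many curves $C$, keeping the degree of $R$ fixed. The locus of fibers with a rational curve of that degree then contains infinitely many hypersurfaces, so it is dense.

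Tyurin degenerations are a standard source of Calabi–Yau threefolds. For instance, take two Fano threefolds with a common anticanonical K3 surface of Picard number one. Blow up one of them along a smooth curve whose class is the sum of the two normal classes. The union can be smoothed [KN], and the smooth fibers have Picard number one [Le]. Theorem 1.3 applies to all of them. The condition $U\subset T$ is also the usual one for forming the mirror family of $D$ [Do], as in the mirror conjecture for Tyurin degenerations [DHT].

**Outline of the paper.** In Section 2, we place the degeneration in a family in which $D$ varies as much as possible. In Section 3, we construct balanced models by the minimal model program. In Section 4, we produce the curves $R\cup C$, using lattice theory and an orbifold Miyaoka–Yau inequality. In Section 5, we lift them to a smooth family of open threefolds, called the neck, and compute the associated periods. In Section 6, we study their deformations. In Section 7, we prove Theorem 1.3.

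**Related works.** The degenerations considered here were studied by Kawamata and Namikawa [KN] and by Tyurin [Ty]. Section 2 is essentially known from these papers and from [Be, Le]. We include a proof of the form that we need.

Obtaining rational curves on a threefold from curves on special K3 surfaces is an idea of Clemens [Cl]. It was developed for complete intersections by Katz, Knutsen and others [Ka, Kn].

Gluing curves that exist only on special K3 surfaces, in order to obtain a curve that deforms, is the method of [BHT, LL, CGL]. We use it in Proposition 4.5. Wilson [Wi2] showed that the rational curves of an elliptic ruled surface can disappear under deformation. Section 6 deals with this kind of obstruction.

## 2. Tyurin degenerations in families

We work over $\mathbb C$. A *Calabi–Yau threefold* is a smooth connected projective threefold with trivial canonical bundle and $H^1(\mathcal O)=0$. Deformation equivalence is generated by smooth proper families of such threefolds over connected bases.

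**Definition 2.1.** A *Tyurin degeneration* is a flat projective family over a disc such that:

1. the total space is smooth with trivial canonical bundle;
2. the non-central fibers are Calabi–Yau threefolds;
3. the central fiber $X_0=Y_1+Y_2$ has two smooth components, meeting transversally along a K3 surface $D$.

Let $L\subset H^2(D,\mathbb Z)$ be the saturation of the sum of the images of the $H^2(Y_j,\mathbb Z)$. Put $\rho=\operatorname{rk}L$ and $T=L^\perp$.

**Lemma 2.2.** *We have $H^i(\mathcal O_{Y_j})=0$ for $i>0$. A smooth fiber $X$ satisfies*
$$h^{2,1}(X)=h^{2,1}(Y_1)+h^{2,1}(Y_2)+21-\rho .$$

*Proof.* The weight spectral sequence [St] gives
$$b_1(X)=b_1(Y_1)+b_1(Y_2),\qquad b_3(X)=b_3(Y_1)+b_3(Y_2)+2(22-\rho).$$
So $H^1(\mathcal O_{Y_j})=0$. Since $K_{Y_j}=-D$, we have $H^3(\mathcal O_{Y_j})=0$, and $H^2(\mathcal O_{Y_j})^\vee=H^1(\mathcal O_{Y_j}(-D))$ injects into $H^1(\mathcal O_{Y_j})$. The formula follows. ∎

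Thus $L$ lies in $\operatorname{Pic}D$, and it contains an ample class. So $T$ has signature $(2,20-\rho)$. Let $\mathbb D_T\subset\mathbb P(T_{\mathbb C})$ be its period domain, of dimension $20-\rho$.

**Lemma 2.3.** *If $\rho\le10$, then $T$ contains $U$.*

*Proof.* By [Ni, Theorem 1.12.4], $L$ embeds primitively in the even unimodular lattice of signature $(2,18)$. The K3 lattice is the orthogonal sum of this lattice and $U$. For $\rho\le 10$, the primitive embedding of $L$ in the K3 lattice is unique up to isometry [Mo, Corollary 2.9]. ∎

**Proposition 2.4.** *There exist a smooth irreducible affine variety $S$, a smooth irreducible divisor $S_0=\{t=0\}\subset S$, and a flat projective morphism $\mathcal X\to S$ with trivial relative dualizing sheaf, with the following properties.*

1. *Over $S\setminus S_0$, it is a complete family of Calabi–Yau threefolds deformation equivalent to $X$.*
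2. *The preimage of $S_0$ is $\mathcal Y_1+\mathcal Y_2$, with each $\mathcal Y_j$ smooth over $S_0$. The intersection $\mathcal D=\mathcal Y_1\cap\mathcal Y_2$ is a family of K3 surfaces $D_s$, along which the morphism has the local form $xy=t$.*
3. *The local period maps $S_0\to\mathbb D_T$ are submersions.*

*Proof.* Consider the exact sequence
$$0\to T_{X_0}\to T_{Y_1}(-\log D)\oplus T_{Y_2}(-\log D)\to T_D\to0 .$$
The map $T_{Y_j}(-\log D)\to T_D$ is identified with the residue $\Omega^2_{Y_j}(\log D)\to\Omega^1_D$. On $H^1$, its kernel has dimension $h^{2,1}(Y_j)$, and its image is the orthogonal of $H^2(Y_j)$ in $H^{1,1}(D)$. Hence $H^1(T_{X_0})\to H^1(T_D)$ has rank $20-\rho$, and $h^1(T_{X_0})=h^{2,1}(X)-1$.

We have $\mathcal Ext^1(\Omega^1_{X_0},\mathcal O)\simeq\mathcal O_D$. So the Kuranishi space of $X_0$ has embedding dimension at most $h^{2,1}(X)$. Its dimension is at least $h^{2,1}(X)$, by openness of versality and the Bogomolov–Tian–Todorov theorem for the smooth fibers. It is therefore smooth.

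By Lemma 2.2 and duality, $H^1(\mathcal O_{X_0})=H^2(\mathcal O_{X_0})=0$. So the Hilbert scheme of a sufficiently ample embedding of $X_0$ is smooth over the Kuranishi space. Let $S$ be a neighborhood of the point $0=[X_0]$ in this Hilbert scheme.

Near a point of $D$, the family has an equation $xy=\varphi(z,b)$, with $z\in D$ and $b\in S$. The derivative of $\varphi$ in $b$ is given by the non-zero map $T_0S\to H^0(\mathcal O_D)$. Hence the critical locus $\mathcal D=\{x=y=\varphi=0\}$ is smooth, and the normal bundle of $D$ in $\mathcal D$ is the trivial bundle given by the kernel of this map.

Since $H^1(\mathcal O_D)=0$, deformations of $D$ fiber a neighborhood of $D$ in $\mathcal D$. Each of them is compact, so it maps to a point of $S$. Thus $\mathcal D$ is smooth over a smooth divisor $S_0=\{t=0\}$, and $\varphi$ is $t$ times a unit. The space $T_0S_0$ surjects onto $H^1(T_{X_0})$, which gives (3) near $0$. We conclude by passing to an étale neighborhood of $0$. ∎

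To *shrink* $S$ means to replace it by an affine open subset meeting $S_0$. We do this freely, and "ample" means relatively ample after shrinking. By (3), a very general $D_s$ has Picard group $L$. So every divisor on $\mathcal D$ restricts to a class orthogonal to $T$.

## 3. Balanced models

**Definition 3.1.** A *model* is a normal $\mathbb Q$-factorial variety $\mathcal X'$, projective over $S$, with a birational map to $\mathcal X$ that is an isomorphism in codimension one, over $S\setminus S_0$, and at the generic point of $\mathcal D$. We write $\mathcal Y_j'$ and $\mathcal D'$ for the strict transforms.

**Lemma 3.2.** *We have $\mathcal Y'_1\cap\mathcal Y_2'=\mathcal D'$. After shrinking $S$, the surface $D'_s$ has Du Val singularities and minimal resolution $D_s$. At every smooth point of $D_s'$, the morphism $\mathcal X'\to S$ has the local form $xy=t$.*

*Proof.* The pair $(\mathcal X',\mathcal Y_1'+\mathcal Y_2')$ is crepant to $(\mathcal X,\mathcal Y_1+\mathcal Y_2)$. Its log canonical centers are therefore $\mathcal Y_1'$, $\mathcal Y_2'$ and $\mathcal D'$, and it is dlt. The strata of a dlt pair are its log canonical centers, and they are normal [Ko, Theorem 4.16]. This gives the first assertion.

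Adjunction gives $K_{D'_s}+\mathrm{Diff}\equiv0$. On the minimal resolution, the canonical class plus an effective divisor is thus numerically trivial. That resolution is birational to a K3 surface, so its canonical class is effective, and both terms vanish. This proves the second assertion, and that $\mathrm{Diff}=0$.

Let $p$ be a smooth point of $D'_s$. Take the index one cover of $\mathcal Y_1'$ at $p$, which has a single point over $p$. It is étale over the smooth locus, so the pulled-back pair is dlt [KM, 5.19, 5.20]. Hence the preimage of $\mathcal D'$ is normal. By adjunction and the ramification formula, it is unramified over $\mathcal D'$ in codimension one. By purity it is étale over $p$, so the cover is trivial.

Thus $\mathcal Y'_1,\mathcal Y'_2$ have local equations $x,y$ with $xy=t$. The ring $\mathcal O/(x,y)$ is Cohen–Macaulay and generically reduced, so it is the regular ring $\mathcal O_{\mathcal D',p}$. The last assertion follows. ∎

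Let $N\in\operatorname{Pic}(D_s)_{\mathbb Q}$ be the pullback of $\mathcal Y'_1$. On the smooth locus of $D'_s$, it is the normal bundle of $D_s'$ in $Y'_{2,s}$.

A *cap* at a smooth point $p\in D'_s$ is a smooth rational curve $e$ in the smooth locus of $Y'_{2,s}$, with normal bundle $\mathcal O\oplus\mathcal O(-1)$, that meets $D'_s$ only at $p$ and transversally. The small deformations of $e$ sweep out a $\mathbb P^1$-bundle of codimension two in $\mathcal X'$, with normal bundle $\mathcal O(-1)^2$ on each fiber. Their endpoints trace a germ $Z'$ of a divisor in $\mathcal D'$, smooth over $S_0$.

Locally we can flop this $\mathbb P^1$-bundle. This is the elementary modification of type I [FM], with parameters. It blows down $\mathcal Y'_2$ and blows up $\mathcal Y'_1$ along $Z'$. It preserves the smooth fibers, the double locus and the local form $xy=t$, and it replaces $N$ by $N+Z'$.

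**Definition 3.3.** A *balanced model* consists of a model $\mathcal X'$, a globally generated Cartier divisor $G$ on $\mathcal X'$ that is ample over $S\setminus S_0$, and a family $\mathcal Z\subset\mathcal D$ of reduced curves $Z_s$, possibly empty. We require the following.

1. The class $\ell=G|_{D_s}$ satisfies $\ell^2>0$.
2. There is an open subset $\mathcal Z^\circ\subset\mathcal Z$, smooth over $S_0$, whose complement is finite over $S_0$. At each point of $\mathcal Z^\circ$ there is a cap $e$ with $G\cdot e=0$ whose deformations have their endpoints on $\mathcal Z$.
3. We have $0\le-N\cdot\ell\le\frac12Z_s\cdot\ell$.

**Theorem 3.4.** *A balanced model exists, after shrinking $S$ and possibly exchanging $\mathcal Y_1$ and $\mathcal Y_2$.*

*Proof.* For a divisor $A$ on a model, put $\nu(A)=N\cdot A|_{D_s}$. If $\nu$ vanishes on an ample divisor of some model, we take a multiple of that divisor for $G$, and $\mathcal Z=\emptyset$. So we may assume that each model is *negative* or *positive*, according to the constant sign of $\nu$ on its ample cone. Exchanging the components changes this sign, so we may assume that $\mathcal X$ is negative.

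*Step 1 (run the minimal model program).* Let $A$ be ample on $\mathcal X$. For small $\epsilon>0$, the divisor $\frac12\mathcal Y_2+\epsilon A$ is negative on a family of curves covering $\mathcal Y_2$. Run the minimal model program for $K_{\mathcal X}+\frac12\mathcal Y_2+\epsilon A$ over $S$, with scaling of $A$. It terminates [BCHM, Corollary 1.4.2], and the covering family forces it to contract $\mathcal Y_2$.

Every contracted ray is negative on $\mathcal Y_2$, so the contracted curves lie in $\mathcal Y_2$. We obtain a sequence of flips, followed by the divisorial contraction of $\mathcal Y_2$.

*Step 2 (locate the wall).* Let $f\colon\mathcal X'\to\overline{\mathcal X}$ be one of these contractions, with $\mathcal X'$ a negative model. Let $G$ be the pullback of a very ample divisor. Then $\mathcal Y_1'$ is $f$-ample, so $\mathcal Y_1'+mG$ is ample for large $m$. Hence $N^2+mN\cdot\ell<0$ for large $m$.

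If $\ell=0$, then $N^2>0$. If $\ell\neq0$ and $\ell^2=0$, then $\ell$ is a sum of contracted curves, so $N\cdot\ell>0$. Both cases are impossible. Therefore
$$\ell^2>0,\qquad \nu(G)\le0 .$$
In particular, $\mathcal D'$ is not contracted. So if $f$ is small, its flip $\mathcal X^+$ is again a model.

We stop at the first contraction such that either $\mathcal X^+$ is positive or $f$ is divisorial.

*Step 3 (slice).* The threefold $Y=Y'_{2,s}$ is terminal for general $s$. Indeed, the total spaces are terminal, so $K+\mathcal Y_2$ restricts to the canonical class of $\mathcal Y_2$ at each stage. On a common resolution of a flip, the two pullbacks of $K+\mathcal Y_2$ differ by an effective divisor whose support is the preimage of the flipping locus [KM, 3.38, 3.39]. Restricting this divisor shows that the discrepancies of $\mathcal Y_2$ do not decrease, and that they increase strictly over the flipping locus. So terminality is preserved.

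In particular, $Y$ has isolated singularities. A general member $\Sigma$ of $|G|$ on $Y$ is a smooth surface and a union of fibers of $f$. The curve $\Xi=\Sigma\cap D'_s$ is smooth and irreducible, and its self-intersection on $\Sigma$ is $\nu(G)$. Every contracted curve $e\subset\Sigma$ satisfies $-K_\Sigma\cdot e=\Xi\cdot e>0$. If $e$ is a $(-1)$-curve, it is a cap, because the normal bundle of $\Sigma$ is trivial on $e$.

Let $\mathcal Z$ be the closure of the endpoints of these caps, as $s$ and $\Sigma$ vary. In both cases below, $Z_s$ is a curve or is empty, and $z=Z_s\cdot\ell$ is the number of endpoints on $\Xi$.

*Step 4 (the small case).* Here $f|_\Sigma$ is birational. The contracted curves are $(-1)$-curves, and they are disjoint because their intersection form is negative definite. By uniqueness of flips, the flip is the elementary modification near each of them. It contracts $z$ curves on $\Sigma$, each meeting $\Xi$ once. So, writing $\nu^+$ for the function $\nu$ of $\mathcal X^+$, we have
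$$\nu(G)\le0\le\nu^+(G)=\nu(G)+z .$$
If $-\nu(G)\le z/2$, then $\mathcal X'$ is balanced. Otherwise $\nu^+(G)\le z/2$. Then $\mathcal X^+$ is balanced after exchanging the components, with the flopped curves as caps.

*Step 5 (the divisorial case).* Since $\ell^2>0$, the image of $Y$ is a surface. So $\Sigma$ is a conic bundle over a curve, and $\Xi$ is a bisection. Each singular fiber consists of two caps. Let $\delta_1$ be the number of singular fibers whose two endpoints are distinct, and $\delta_2$ the number of the others. Then $z\ge2\delta_1$. The number $r$ of ramification points of $\Xi$ over the base is at least $\delta_2$.

Contract one cap in each singular fiber. The image of $\Xi$ is a smooth bisection of a geometrically ruled surface, so its square is $2r$ by adjunction. Thus
$$-\nu(G)=\delta_1+\delta_2-2r\le\delta_1\le z/2,$$
and $\mathcal X'$ is balanced. ∎

From now on we fix a balanced model. Let $D_s^\circ\subset D_s$ be the complement of the curves orthogonal to $\ell$. These sets form an open subset $\mathcal D^\circ\subset\mathcal D$. By Lemma 3.2, it embeds in $\mathcal X'$, and the local form $xy=t$ holds along it.

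## 4. Capped curves on the double surface

Assume from now on that $T$ contains $U$. We work over a small polydisc in $S_0$, with a marking of $H^2(D_s,\mathbb Z)$ and a holomorphic family of non-zero 2-forms $\omega_s$. For $0\ne\theta\in T_{\mathbb R}$, put
$$\mathrm{NL}(\theta)=\{s:\omega_s\cdot\theta=0\}.$$
By Proposition 2.4(3), the function $\omega_s\cdot\theta$ has non-zero differential at its zeros. Likewise, the hypersurfaces attached to non-proportional classes meet transversally.

**Lemma 4.1.** *Let $B$ be a non-empty open subset of the polydisc. There exist integers $m_j\to\infty$ and pairwise non-proportional classes $\theta_j\in T$ with*
$$(m_j\ell+\theta_j)^2=-2,\qquad\theta_j\cdot T=\mathbb Z,$$
*such that all the $\mathrm{NL}(\theta_j)$ meet one relatively compact open subset of $B$.*

*Proof.* The rank of $T$ is at least 3. So the real vectors $\phi$ with $\phi^2=-\ell^2$ and $\mathrm{NL}(\phi)\cap B\ne\emptyset$ form a non-empty open subset of a quadric. The quadric has a rational point in $U$, so its rational points are dense.

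Choose $r\in U$ with $r^2=-2$, and note that $r\cdot U=\mathbb Z$. Choose a rational point $\phi=\psi/a$ of the open subset, with $\psi\in T$ and $a\in\mathbb Z_{>0}$, such that $\psi$ is not proportional to $r$ and $c=r\cdot\psi\ne0$. Choose $u\in T\cap\psi^\perp$ with $u^2\neq0$ and with $r,\psi,u$ linearly independent. Following the formula for Eichler transvections, put
$$n_j=j\,(r\cdot u)+\tfrac12j^2c\,u^2,\qquad \theta_j=r+jcu-n_j\psi,\qquad m_j=a|n_j| .$$
Expanding gives $\theta_j^2=-2-m_j^2\ell^2$. The vectors $\theta_j/j^2$ converge to a non-zero multiple of $\phi$. So for large $j$, the hypersurface $\mathrm{NL}(\theta_j)$ passes near a given point of $\mathrm{NL}(\phi)\cap B$.

Choose $v\in T$ orthogonal to $u$ and $\psi$, with $c'=r\cdot v\neq0$. Keep only the large $j$ divisible by $c'$. Then $\theta_j\cdot v=c'$ and $\theta_j\equiv r$ modulo $c'T$, so $\theta_j\cdot T=\mathbb Z$. These vectors are primitive and have distinct squares, so they are pairwise non-proportional. ∎

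**Lemma 4.2.** *Let $m>0$ and $\theta\in T$ satisfy $(m\ell+\theta)^2=-2$ and $\theta\cdot T=\mathbb Z$. For very general $s\in\mathrm{NL}(\theta)$, the class $m\ell+\theta$ is represented by a smooth rational curve contained in $D_s^\circ$.*

*Proof.* We have $\operatorname{Pic}(D_s)_{\mathbb Q}=L_{\mathbb Q}\oplus\mathbb Q\theta$. The class is effective by Riemann–Roch. Write it as a sum of irreducible curves, with classes $\mu_i\ell+\lambda_i\theta+w_i$, where $w_i\in L_{\mathbb Q}\cap\ell^\perp$. Then $\mu_i\ge0$, $\sum\mu_i=m$ and $\sum\lambda_i=1$. Pairing with $T$ shows that the $\lambda_i$ are integers. If $\lambda_i\ne0$, then
$$-2\le\mu_i^2\ell^2-\lambda_i^2(m^2\ell^2+2)+w_i^2\le-2 .$$
This forces $\mu_i=m$ and $w_i=0$. So there is exactly one such component, and its class is $m\ell+\theta$. It is smooth and rational by adjunction.

The same inequality shows that a curve orthogonal to $\ell$ has zero $\theta$-component. Such a curve is therefore disjoint from ours. ∎

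**Lemma 4.3.** *Let $\Phi$ be a reduced curve on a projective K3 surface. There is a constant $c$, depending only on $\Phi^2$ and on the number of components of $\Phi$, with the following property.**Every smooth rational curve $C\not\subset\Phi$ meets $\Phi$ transversally in at least $\frac59\,C\cdot\Phi-c$ smooth points of $\Phi$.*

*Proof.* We use Langer's inequality [La, Theorem 0.1]. If $(M,\Delta)$ is a log canonical projective surface pair and a multiple of $K_M+\Delta$ is effective, then $(K_M+\Delta)^2\le3e_{\rm orb}(M,\Delta)$. For an orbifold, $e_{\rm orb}$ is the Euler characteristic in which each point is weighted by the inverse order of its local group.

A bounded number of blow-ups gives a surface $M$ on which the strict transform $\tilde\Phi$ is smooth. Put $\Delta=\frac12(\tilde C+\tilde\Phi)$. Let $m_x$ be the intersection multiplicities of the two curves. Their sum $d$ equals $C\cdot\Phi+O(1)$. All other intersection numbers among $K_M,\tilde C,\tilde\Phi$ are bounded, as are the Euler characteristics of $M,\tilde C,\tilde\Phi$.

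The pair is an orbifold, and its local group at $x$ is dihedral of order $4m_x$. So the inequality reads
$$\frac12\sum_x m_x\le\sum_x\frac{3}{4m_x}+O(1).$$
For $m\ge2$, we have $2m-3/m\ge\frac54m$. If $d_1$ counts the points with $m_x=1$, it follows that $\frac54(d-d_1)\le d_1+O(1)$. Only boundedly many points of $\tilde C$ lie on exceptional curves, so the lemma follows. ∎

**Definition 4.4.** A *capped curve* is a map $f\colon\Gamma\to D_s^\circ$ together with a finite set of smooth points of $\Gamma$, called *cap points*, such that:

1. $\Gamma$ is a connected nodal curve of genus zero with one or two components, and $f$ is injective outside a finite set;
2. each cap point maps to $\mathcal Z^\circ$, and $f$ is transversal to $Z_s$ there;
3. each component $\Gamma_a$ carries exactly $-N\cdot f_*\Gamma_a$ cap points.

Such a map is isolated among the genus zero stable maps into $D_s$. Indeed, $D_s$ is not uniruled, so the image cannot move, and the image is a reduced cycle.

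We also use the standard dimension estimate for stable maps. Consider a smooth family of $n$-dimensional complex manifolds with trivial canonical bundle, over a smooth base $B$. Every irreducible component of the relative space of genus zero stable maps has dimension at least
$$\dim B+n-3.\tag{4.1}$$

**Proposition 4.5.** *Let $d_1$ be an integer. There exist an integer $d_0>d_1$, pairwise non-proportional classes $\theta_j\in T$, points $s_j\in\mathrm{NL}(\theta_j)$ in a compact subset of the polydisc, and capped curves $R_j\cup C_j\to D^\circ_{s_j}$, for $j\geq 1$, such that:*

1. *the class of $R_j$ is a multiple of $\ell$, and $\ell\cdot R_j=d_0$;*
2. *$C_j$ is embedded, has class $m_j\ell+\theta_j$, and satisfies $\ell\cdot C_j>d_1$;*
3. *the two branches at the node are immersed and transversal.*

*Proof.* Consider a smooth rational curve of class $m\ell+\theta$ with $\theta\neq0$. If $Z_s\cdot\ell=0$, it needs no cap points. Otherwise it needs at most $\frac12m\,Z_s\cdot\ell$ of them, by Definition 3.3(3), while Lemma 4.3 provides $\frac59m\,Z_s\cdot\ell-O(1)$ admissible points. So for large $m$, we can choose cap points that avoid any one given point.

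By Lemmas 4.1 and 4.2, there are a large integer $m$, a class $\theta$, and a point $s_*$ such that $D^\circ_{s_*}$ contains smooth rational curves $R^\pm$ of classes $m\ell\pm\theta$. Their intersection number is positive. Glue them at one common point, and choose cap points. The resulting stable map has class $2m\ell$.

Deform it in the 20-dimensional Kuranishi family of $D_{s_*}$. Its deformation space has dimension at least 19 by (4.1), and it is finite over the base. Its image is therefore the whole smooth hypersurface germ on which $\ell$ remains algebraic.

So the stable map deforms to $D_s$ for every $s$ in a neighborhood $B$ of $s_*$. For $s\notin\mathrm{NL}(\theta)$, the node must be smoothed, and we obtain an irreducible curve $R_s$. The conditions of Definition 4.4 are open, so $R_s$ is capped if $B$ is small. Put $d_0=2m\ell^2$.

Now apply Lemma 4.1 to $B\setminus\mathrm{NL}(\theta)$. Lemma 4.2 gives points $s_j$ and curves $C_j$ of increasing degree. Put $R_j=R_{s_j}$. Apply Lemma 4.3 to the image of $R_j$, whose class is fixed. For large $j$, it gives a transversal intersection with $C_j$ away from the cap points of $R_j$. Glue there, and choose the cap points of $C_j$ away from the node. ∎

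## 5. The neck and its periods

Fix a capped curve $f\colon\Gamma\to D^\circ_{s_1}$. We lift it to the central fiber of a smooth family.

In the image $f(\Gamma)$, separate the branch at each cap point from the other branches, and attach the corresponding cap. We obtain a compact curve mapping to the smooth locus of $\mathcal X'$ by a local embedding. Take an immersed neighborhood of it: a complex manifold $W$ containing the curve, with a local biholomorphism $W\to\mathcal X'$ that extends the map.

After shrinking $W$, the families of small deformations of the attached caps are closed and pairwise disjoint. Flop them to obtain $W^+$. Its double locus $\mathcal D_W$ is étale over $\mathcal D^\circ$, and $N$ is replaced on it by a line bundle $N^+$. By Definition 4.4(3), $N^+$ has degree zero on each component of $\Gamma$. So its pullback to $\Gamma$ is trivial.

Choose coordinates $(s,t)$ on $S$ near $s_1$. Let $\tilde S$ be the double cover $t=\tau^2$, with base point $b_0=(s_1,0)$. In $W^+\times_S\tilde S$, blow up $\mathcal D_W$ and remove the strict transforms of the two components.

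**Definition 5.1.** The resulting family $\mathcal V\to\tilde S$ is the *neck* of the capped curve.

Near $\tau=0$, it is given by $x=\tau u$, $y=\tau/u$, with $u\in\mathbb C^*$. So it is smooth over $\tilde S$. Its fiber $V_s$ over $(s,0)$ is the $\mathbb C^*$-bundle associated with $N^+$. Its fiber over a point with $\tau\ne0$ maps to the Calabi–Yau threefold $X_{s,\tau^2}$ by a local biholomorphism.

A generator $\Omega$ of the relative dualizing sheaf of $\mathcal X'$ induces a nowhere vanishing relative 3-form on $\mathcal V$. After rescaling $\omega_s$, its restriction to $V_s$ is $\frac{du}u\wedge\omega_s$.

The lifts $\tilde f\colon\Gamma\to V_{s_1}$ of $f$ form a single $\mathbb C^*$-orbit $O$. The curves $\lambda\tilde f$ with $|\lambda|=1$ sweep out a compact 3-cycle $\gamma$. Transport it to the nearby fibers of $\mathcal V$, and define the *period*
$$P_\Gamma(s,\tau)=\int_\gamma\Omega .$$
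This function is holomorphic near $b_0$. It is additive over the components of $\Gamma$, and it satisfies
$$P_\Gamma(s,0)=2\pi i\;\omega_s\cdot f_*[\Gamma].\tag{5.1}$$

**Lemma 5.2.** *If $R$ is a component of $\Gamma$ whose class is a multiple of $\ell$, then $P_R$ vanishes identically.*

*Proof.* We show that the cycle is rationally a boundary in a nearby smooth fiber $X_{s_1,t}$. Wherever the local form $xy=t$ holds, a 2-cycle in the double locus has a *tube* in the nearby fiber, formed by the vanishing circles over it. By construction, our cycle is the tube over $R$ for the family $W^+$.

The families $W$ and $W^+$ agree away from the caps. So their tubes over $R$ can be chosen to agree outside small regular neighborhoods of the caps. In such a neighborhood, the nearby fiber is glued from two pieces. The piece near $Y_2'$ has the homotopy type of the cap minus its endpoint. The piece near $Y_1'$ retracts onto the gluing circle. Their union is contractible, so the two tubes are homologous.

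We may therefore use the tube for $\mathcal X'$, whose class depends only on the class of $R$ in $H_2(D^\circ_{s_1},\mathbb Q)$. This group injects into $H_2(D_{s_1},\mathbb Q)$, because the removed curves form trees of rational curves. So it suffices to treat $\mathcal G\cap D'_{s_1}$, where $\mathcal G$ is a general member of $|G|$.

The tube over this curve is a real hypersurface in the compact surface $\mathcal G\cap X_{s_1,t}$. It separates the part specializing to $Y_1'$ from the part specializing to $Y_2'$. Hence it is a boundary. ∎

## 6. The moduli space of stable maps into the neck

Put $h=\dim S$. Let $\Gamma$ be a capped curve of class $m\ell+\theta$, with $0\ne\theta\in T$. By (5.1), the equation $P_\Gamma=0$ defines a smooth hypersurface germ $H\subset\tilde S$ at $b_0$. It meets $\{\tau=0\}$ transversally along $\mathrm{NL}(\theta)$.

Let $\mathfrak M(\Gamma)$ be a neighborhood of $O$ in the space of genus zero stable maps into the fibers of $\mathcal V\to\tilde S$. These maps have no non-trivial automorphisms, so $\mathfrak M(\Gamma)$ is an analytic space. Since $f$ is isolated, we can choose the neighborhood so that its fiber over $b_0$ is $O$ and all its fibers have dimension at most one.

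We call an irreducible component *dominant* if its map to $\tilde S$ has generic rank $h$.

**Proposition 6.1.** *Every irreducible component $\mathcal M$ of $\mathfrak M(\Gamma)$ that meets $O$ has dimension $h$ and contains $O$. If it is not dominant, then near each point of $O$ it maps to $H$ by an open map.*

*Proof.* Over $\tau=0$, the space $\mathfrak M(\Gamma)$ lies above $\mathrm{NL}(\theta)$, which has dimension $h-2$. So this part has dimension at most $h-1$. On the other hand, $\dim\mathcal M\ge h$ by (4.1).

It follows that $\dim\mathcal M=h$, and that $\mathcal M\cap\{\tau=0\}$ has pure dimension $h-1$. Its fibers over $\mathrm{NL}(\theta)$ therefore have dimension one at every point. Thus $O\subset\mathcal M$.

Suppose that $\mathcal M$ is not dominant. Then all its non-empty fibers have pure dimension one. The coordinate $\lambda$ of $O\simeq\mathbb C^*$ extends to a neighborhood of $O$: evaluate $u$ at the point where the stable map crosses a fixed local transversal.

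Fix a circle $|\lambda|=r$ in $O$. Near this circle, $\mathcal M$ is finite over $A\times B$, where $A$ is an annulus and $B$ is a neighborhood of $b_0$. Each non-empty fiber $\mathcal M_b$ is then a finite branched cover of $A$. So it contains a loop that maps to a positive multiple of the circle.

The stable maps along this loop sweep out a 3-cycle in $\mathcal V_b$. For $b$ near $b_0$, the loop is homotopic in $\mathfrak M(\Gamma)$ to that multiple of the original circle, within a small neighborhood of the circle. So the cycle is homologous to the same multiple of the transport of $\gamma$.

But the cycle factors through a complex surface, namely the universal curve over $\mathcal M_b$, and $\Omega$ pulls back to zero on that surface. Therefore $P_\Gamma(b)=0$.

So $\mathcal M$ maps locally to the manifold $H$ of dimension $h-1$, with fibers of dimension one. Such a map is open. ∎

Now let $\Gamma=R\cup C$ be one of the curves of Proposition 4.5. Its component $C$ is itself capped, and we form $\mathfrak M(C)$ in the same neck. By Lemma 5.2, $P_\Gamma=P_C$. So the two curves define the same hypersurface $H$.

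**Theorem 6.2.** *Assume that neither $\mathfrak M(C)$ nor $\mathfrak M(\Gamma)$ has a dominant component meeting its orbit of lifts. Fix a lift $\tilde R\cup\tilde C$ of $\Gamma$. Then for every $b\in H$ near $b_0$, there is a map $\mathbb P^1\to\mathcal V_b$ close to $\tilde R$.*

*Proof.* *Step 1 (construct a divisor).* The restriction of $V_{s_1}$ to $C$ is $C\times\mathbb C^*$. So the normal bundle of $\tilde C$ in $V_{s_1}$ is an extension
$$0\to\mathcal O\to N_{\tilde C}\to\mathcal O(-2)\to0 .$$
Its sections form a line, and a non-zero section vanishes nowhere.

The space of deformations of $\tilde C$ in the family $\mathcal V|_H\to H$ thus has embedding dimension at most $1+\dim H=h$. By Proposition 6.1, it has dimension $h$. So it is smooth, and smooth over $H$.

Its universal curve embeds near $\tilde C$ as a smooth divisor $E$ in a neighborhood of $\tilde C$ in $\mathcal V|_H$. The fiber of $E$ over $b_0$ is an open subset of $C\times\mathbb C^*$. Therefore $E\cdot\tilde C=-2$. By Proposition 4.5(3), the branch of $\tilde R$ at the node is transversal to $E$.

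*Step 2 (keep the node).* Let $\mathcal M$ be a component of $\mathfrak M(\Gamma)$ through the chosen lift. Near that point, it maps to $H$ by Proposition 6.1. We claim that all nearby points of $\mathcal M$ have nodal source.

Otherwise, there is a holomorphic arc in $\mathcal M$ along which the node is smoothed. Its total curve $\mathcal C$ has local equation $\xi\eta=\epsilon^n$ at the node, for some $n\ge1$. On this normal surface, $C^2=-1/n$ and $C\cdot R=1/n$.

Restrict to a small neighborhood of $C$ in $\mathcal C$. The pullback of $E$ is an effective Cartier divisor there, because it does not contain the branch of $R$. Write it as $aC+\Theta$, where $\Theta$ is effective and contains no component of the central fiber. Intersecting with $C$, and with the branch of $R$, gives
$$-2=-\frac an+\Theta\cdot C,\qquad 1=\frac an+\Theta\cdot R .$$
The first equation gives $a/n\ge2$, and the second gives $a/n\le1$. This contradiction proves the claim.

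*Step 3 (discard a component).* The map $\mathcal M\to H$ is open. So over every $b\in H$ near $b_0$, there is a stable map with nodal source close to $\tilde R\cup\tilde C$. Restrict it to the component close to $\tilde R$. ∎

## 7. Rational curves on the smooth fibers

**Theorem 7.1.** *Let $X$ be a Calabi–Yau threefold that is deformation equivalent to a smooth fiber of a Tyurin degeneration with $U\subset T$. Then $X$ contains a rational curve, and rational curves are Zariski dense in a very general small deformation of $X$.*

*Proof.* *Step 1 (pass to the generic fiber).* A sufficiently ample embedding of a Calabi–Yau threefold gives a smooth point of the Hilbert scheme, near which the universal family is complete. Density of rational curves in a very general small deformation is thus equivalent to density in the geometric generic fiber over that component. So this property is locally constant in families. By specialization, it implies that the threefold itself contains a rational curve.

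It therefore suffices to prove density for the geometric generic fiber of the balanced model $\mathcal X'\to S$. Suppose that it fails. Then all rational curves on that fiber lie in a divisor $\mathcal A\subset\mathcal X'$, all of whose components dominate $S$.

For $d>0$, let $S(d)$ be the set of points of $S\setminus S_0$ whose fiber has a rational curve of $G$-degree at most $d$ that is not contained in $\mathcal A$. This set is constructible and not dense. Hence
$$\overline{S(d)}\cap S_0\ \text{ is a proper closed subset of }S_0 .\tag{7.1}$$

*Step 2 (avoid the divisor).* Perform the base change and blow-up of Section 5 on $\mathcal X'$ itself, along $\mathcal D^\circ$. The locus $\tau=0$ of the resulting algebraic family is a $\mathbb C^*$-bundle over $\mathcal D^\circ$. The strict transform $\tilde{\mathcal A}$ of $\mathcal A$ meets it in a proper closed subset.

So the points of $\mathcal D^\circ$ whose whole fiber lies in $\tilde{\mathcal A}$ form a proper closed subset $\mathcal Q$. After shrinking $S$, each $Q_s$ lies in a curve of $\ell$-degree at most some fixed integer $d_1$.

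Apply Proposition 4.5 with this $d_1$. Neither $R_j$ nor $C_j$ is contained in $\mathcal Q$. Away from the caps, the neck of $R_j\cup C_j$ is étale over the algebraic family just described. So we can choose a lift in which each component has a point, away from the caps, that lies outside $\tilde{\mathcal A}$.

Every nearby stable map with $\tau\neq0$ then gives rational curves in a smooth fiber, none of which is contained in $\mathcal A$. The same holds for deformations of either component alone.

Since $G$ is globally generated and has degree zero on the caps, it induces a line bundle on $W^+$ and on $\mathcal V$. So the $G$-degree of each such stable map equals the $\ell$-degree of the curve from which it deforms.

*Step 3 (conclude).* No $S(d)$ is dense, and each component meeting an orbit of lifts contains the whole orbit. So by Step 2, the hypothesis of Theorem 6.2 holds for every $j$.

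Let $H_j$ be the corresponding hypersurface. By that theorem, every point of $H_j$ near $(s_j,0)$ with $\tau\ne0$ maps into $S(d_0)$. Letting $\tau$ tend to zero shows that $\overline{S(d_0)}\cap S_0$ contains the germ of $\mathrm{NL}(\theta_j)$ at $s_j$.

The hypersurfaces $\mathrm{NL}(\theta_j)$ have no common components, and the points $s_j$ lie in a compact subset of the polydisc. A proper analytic subset has only finitely many irreducible components meeting a compact set. This contradicts (7.1). ∎
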